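# The gap between the Neumann and Dirichlet spectra is at least of surface order

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every bounded open set in $\mathbb R^d$, $d\ge2$, and at every energy, we bound the number of negative eigenvalues of the Dirichlet-to-Neumann map from below by a dimensional constant times the perimeter, measured at the scale of one wavelength. It follows that $\mu_{k+\lceil c_dk^{1-1/d}\rceil}\le\lambda_k$ for all domains and all $k$, as conjectured by Freitas and Gama. We also prove the Levine–Weinberger inequality $\mu_{k+d}\le\lambda_k$ without convexity for all $d\ge60$, and Filonov's conjecture that the index shift is exponentially large in $d$.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be nonempty, bounded and open. Let $\lambda_k$ and $\mu_k$, $k\ge1$, be the Dirichlet and Neumann eigenvalues of $-\Delta$, defined by min–max. Let $N_D(\lambda)$ and $N_N(\lambda)$ count those not exceeding $\lambda$. Put
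$$q_\lambda(u)=\int_\Omega\big(|\nabla u|^2-\lambda|u|^2\big),$$
and let $m(\lambda)$ be the supremum of the dimensions of subspaces of $\{u\in H^1(\Omega):-\Delta u=\lambda u\}$ on which $q_\lambda$ is negative definite.

For a regular domain, $m(\lambda)$ counts the negative eigenvalues of the Dirichlet-to-Neumann map, which is minus the M-function $M(\lambda)$ of Ryzhov [R]. This index is how the M-function compares the two boundary conditions: away from the two spectra it equals $N_N-N_D$ (Friedlander [Fr], Safarov [S]). We need only
$$N_N(\lambda)-N_D(\lambda)\ge m(\lambda).\tag{1.1}$$
As in [F1], this follows from min–max, because solutions are $q_\lambda$-orthogonal to $H_0^1(\Omega)$.

### Previous results

- Friedlander [Fr] and Filonov [F1] proved $\mu_{k+1}\le\lambda_k$ for general domains.
- Levine and Weinberger [LW] proved $\mu_{k+d}\le\lambda_k$ for convex domains. This is conjectured for all domains [LMP, Conjecture 3.2.42]. For planar Lipschitz domains it is known in the simply connected case [Ro] and for $k=1$ [TZ]. To my knowledge the full conjecture was not known in any dimension $d\ge2$.
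- Filonov [F2] obtained an index shift $C(e/2)^d$ for $k=1$, and for all $k$ on convex domains. He conjectured an exponential shift for all domains and all $k$ [F2, Conjecture 1.5].
- For Lipschitz domains, Safarov and Filonov [SF] proved $N_N-N_D\ge C(\Omega)\lambda^{(d-3)/2}$. The expected order $\lambda^{(d-1)/2}$ follows for large $\lambda$ from two-term Weyl asymptotics [I], which need regularity and a condition on periodic billiards.
- Freitas and Gama [FG] deduced a shift $C_\Omega k^{1-3/d}$ for $d\ge4$. Under the billiard condition they obtained $c_dk^{1-1/d}$ for $k\ge k^*(\Omega)$. They conjectured the latter for all domains and all $k$ [FG, Conjecture 1].

### New results

Define the perimeter at the scale of one wavelength by
$$P_\lambda(\Omega)=\lambda^{d/2}\int_{|h|<1}\big|\Omega\,\triangle\,(\Omega+\lambda^{-1/2}h)\big|\,dh .$$
Below, $c_d$ denotes positive constants depending only on $d$.

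**Theorem 1.** For every bounded open $\Omega\subset\mathbb R^d$ and every $\lambda>0$,
$$N_N(\lambda)-N_D(\lambda)\ \ge\ m(\lambda)\ \ge\ c_d\,P_\lambda(\Omega).$$

**Corollary 2.** For every bounded open $\Omega$ and every $k\ge1$,
$$\mu_{k+\lceil c_dk^{1-1/d}\rceil}\le\lambda_k .$$
Moreover, $\liminf_{\lambda\to\infty}\lambda^{-(d-1)/2}(N_N-N_D)\ge c_d\operatorname{Per}(\Omega)$, where the perimeter may be infinite.

This proves the Freitas–Gama conjecture. The cube shows that the exponents are optimal.

**Theorem 3.** Let $d\ge60$ and $W=(2\pi)^{-d}\omega_d|\Omega|\lambda^{d/2}\ge1$, where $\omega_d$ is the volume of the unit ball. Then
$$m(\lambda)\ge \frac{W^{1-10/d}}{25\,d^2}.$$
Consequently $\mu_{k+d}\le\lambda_k$ for every bounded open $\Omega$ and every $k$ when $d\ge60$. There is also an absolute $C>0$ such that $\mu_{k+\lceil C(e/2)^d\rceil}\le\lambda_k$ for all $d\ge2$, all $\Omega$ and all $k$.

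Thus $\mu_{k+d}\le\lambda_k$ holds on all domains except possibly for finitely many pairs $(d,k)$. We do not settle those pairs, and we do not compute $c_d$.

**Method.** In the spirit of the open-systems viewpoint of [R], we generate solutions in $\Omega$ by sources outside $\Omega$, and choose the sources by feedback. With one coordinate as time, the feedback makes the propagating waves evolve unitarily. They then contribute exactly zero to the trace of $q_\lambda$, however often they scatter. The evanescent waves contribute a negative term of order $P_\lambda$ (§§3–4). Finally, this trace cannot be carried by few eigenvalues (§5). Theorem 3 has an independent proof (§6).

## 2. Preliminaries

In §§2–5 we scale to $\lambda=1$ and drop $\lambda$ from $q,m,P$. Put $\chi=1_\Omega$, $L=-\Delta-1$ and $\|U\|_w^2=\int w|U|^2$. Constants in $\lesssim$ depend only on $d$. Fourier transforms are unitary.

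The function $h\mapsto\|\chi(\cdot+h)-\chi\|_1$ is subadditive, so averaging gives
$$\|\chi(\cdot+h)-\chi\|_2^2=\|\chi(\cdot+h)-\chi\|_1\lesssim(1+|h|)P.\tag{2.1}$$
By Plancherel, $P\asymp\int\min(|\eta|^2,1)|\hat\chi|^2$. Averaging (2.1) over $|h|<1/r$ gives $\int_{|\eta|<r}|\eta|^2|\hat\chi|^2\lesssim rP$ for $r\le1$. Hence, for some $r_0=r_0(d)>0$,
$$\int_{|\eta|>r_0}|\hat\chi|^2\gtrsim P.\tag{2.2}$$

*Proof of Corollary 2 from Theorem 1.* Since $\int|\Omega\cap(\Omega+h)|\,dh=|\Omega|^2$, some $|h|\lesssim|\Omega|^{1/d}$ has overlap at most $|\Omega|/2$. So (2.1) gives $|\Omega|\lesssim(1+|\Omega|^{1/d})P$. The Li–Yau inequality $|\Omega|\lambda_k^{d/2}\gtrsim k$ [LY] now gives $P_{\lambda_k}\gtrsim k^{1-1/d}$. The second assertion follows from (2.1) and the lower semicontinuity of total variation, applied to difference quotients of $\chi$. ∎

### Waves in a chosen time direction

Given a unit vector $e$, write $x=(y,t)$ with $t=x\cdot e$ and $y\in\mathbb R^n$, $n=d-1$. Write $\xi=(\xi',\xi_t)$ correspondingly. On the unit sphere put
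$$\kappa=|\xi_t|=(1-|\xi'|^2)^{1/2},\qquad d\nu=\tfrac12\kappa\,d\sigma,\qquad\mathcal K=L^2(\nu).$$
Here $\sigma$ is surface measure, so $d\nu=\frac12d\xi'$ on each hemisphere. For $\alpha,\Psi\in\mathcal K$ define
$$([\alpha]\Psi)(y)=(2\pi)^{-n/2}\int\alpha(\xi)\Psi(\xi)e^{iy\cdot\xi'}d\nu(\xi).$$
Then $[\alpha][\tilde\alpha]^*$ is the Fourier multiplier $\frac12\sum_\pm(\alpha\overline{\tilde\alpha})(\xi',\pm\kappa)\,1_{|\xi'|<1}$. For $g\in L^2(\mathbb R^n)$ we have $\|g[\alpha]\|_{HS}=(2\pi)^{-n/2}\|g\|_2\|\alpha\|_{\mathcal K}$.

### Volterra operators

The next lemma collects standard facts on accretive Volterra operators (cf. [GK]) and spectral averaging (cf. [SW]).

Let $\mathcal U(t,t')$ be a unitary propagator on $\mathcal K$. Let $\mathcal O(t):\mathcal K\to\mathcal Y$ be bounded in Hilbert–Schmidt norm and vanish outside $[t_0,t_1]$. Put $\Lambda=\int\|\mathcal O(t)\|_{HS}^2dt$.

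Let $\mathcal U_z$ be the propagator obtained by adding $-z\mathcal O^*\mathcal O$ to the generator. Let $V_z$ be the operator on $L^2(\mathbb R;\mathcal Y)$ with kernel $1_{t>t'}\mathcal O(t)\mathcal U_z(t,t')\mathcal O(t')^*$. Put $O_z\Psi=\mathcal O(\cdot)\mathcal U_z(\cdot,t_0)\Psi$ and $V=V_0$. By Duhamel's formula,
$$V_z=V(1+zV)^{-1},\qquad O_z=(1+zV)^{-1}O_0,$$
and the Neumann series converge for all $z\in\mathbb C$.

**Lemma 4.** For every $\varepsilon>0$:

(a) $\|(1+\varepsilon V)^{-1}\|\le1$, $\|V_\varepsilon\|\le1/\varepsilon$, and $\|V_\varepsilon\|_{HS}^2\le\Lambda/(2\varepsilon)$.

(b) $\|Vh\|\le2\|h\|/\varepsilon$ on a subspace of codimension at most $2\varepsilon\Lambda$.

(c) $\int_{\mathbb R}O_{i\tau}O_{i\tau}^*\,d\tau\le2\pi$.

*Proof.* The operator norm bounds follow from $V+V^*=O_0O_0^*\ge0$. The Hilbert–Schmidt bound follows from the energy inequality $2\varepsilon\int_{t'}^\infty\|\mathcal O(t)\mathcal U_\varepsilon(t,t')\Psi\|^2dt\le\|\Psi\|^2$.

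By (a), $\varepsilon V_\varepsilon$ has at most $2\varepsilon\Lambda$ singular values above $1/2$. Require $Vh$ to be orthogonal to the corresponding right singular vectors. Then $Vh=V_\varepsilon h+\varepsilon V_\varepsilon Vh$ gives (b).

Finally, $O_{i\tau}O_{i\tau}^*=2\operatorname{Re}V_{i\tau}$. For a unit vector $h$, the function $\operatorname{Re}\langle V_zh,h\rangle$ is harmonic and nonnegative on $\operatorname{Re}z\ge0$, and is at most $1/N$ at $z=N>0$. Poisson's inequality at $N$, with $N\to\infty$, gives (c). ∎

## 3. Where to place the sources

### A positive multiplier

For $|\xi'|<1$ and $\eta\in\mathbb R^d$ put $\varrho=|\xi'+\eta'|^2-1$ and $A_\pm=(\eta_t\pm\kappa)^2+\varrho$. Direct calculation gives
$$\frac{4(\kappa^2+\varrho)}{A_+A_-}=\sum_\pm\frac{2\kappa\pm\eta_t}{\kappa A_\pm}.\tag{3.1}$$
With $de$ the normalized measure on the sphere, define
$$\Phi_e(\eta)=|\eta|^2\int_{|\xi'|<1,\ \varrho>0}\frac{\kappa^2+\varrho}{A_+A_-}\,d\xi',\qquad\Phi=\int\Phi_e\,de .\tag{3.2}$$

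**Lemma 5.** Up to a null set, $\Phi$ is bounded, $\Phi(\eta)/|\eta|^2$ is smooth on $|\eta|<2$, and $\Phi\gtrsim1$ on $|\eta|\ge r_0$.

*Proof.* For $\varrho<0$, interpret (3.1) as a principal value in $\eta_t$, and put $\tilde\kappa=\sqrt{-\varrho}$. Its pairing with a test function is $O(1/(\kappa\tilde\kappa))$, which is integrable in $(\xi',\eta')$.

The map $\xi'\mapsto-\xi'-\eta'$ exchanges $\kappa$ and $\tilde\kappa$. It preserves $A_+A_-=\prod(\eta_t\pm\kappa\pm\tilde\kappa)$ and changes the sign of $\kappa^2+\varrho$. So the region $\varrho<0$ contributes zero, and as distributions
$$4\Phi_e=|\eta|^2\int\operatorname{sgn}(\xi\cdot e)\,(2\xi+\eta)\cdot e\ \operatorname{p.v.}\frac1{|\xi+\eta|^2-1}\,d\sigma(\xi).$$

The average of $\operatorname{sgn}(\xi\cdot e)\,e$ is a positive multiple of $\xi$. Put $r=|\eta|$ and $z=\xi\cdot\eta/r$, and use $2+rz=z(r+2z)+2(1-z^2)$. This gives
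$$\Phi=c_d\,r\ \operatorname{p.v.}\!\int_{-1}^1\frac{(1-z^2)^{(d-1)/2}}{r+2z}\,dz .$$
The integral is continuous in $r$, and is odd and smooth on $(-2,2)$. The right side has a positive limit as $r\to\infty$. On compact subsets of $\{\eta\ne0\}$, the lower bound holds because (3.2) is positive and, by Fatou's lemma, lower semicontinuous. ∎

### Thin parts of the domain

Tile $\mathbb R^d$ by cubes $Q$ of side $l=l(d)\ge4$, fixed in the next proof. Put $v_Q=|\Omega\cap Q|$. Write $Q\sim Q'$ if the cubes touch or coincide. By (2.1),
$$\sum_{Q\sim Q'}v_Q\,(l^d-v_{Q'})\lesssim P.\tag{3.3}$$

Call $Q$ *full* if $v_Q>l^d/2$. Choose a smooth $0\le\psi\le1$ that equals $1$ on full cubes, vanishes at distance $\ge1$ from them, and has $|\nabla\psi|+|\nabla^2\psi|\lesssim1$. By (3.3),
$$w_0:=\max\big(|\chi-\psi|,\,1_{\operatorname{supp}\nabla\psi}\big)\quad\text{satisfies}\quad\int w_0\lesssim P.$$

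**Lemma 6.** There is $v_*=v_*(d)\in(0,1)$ such that the number of cubes with $0<v_Q\le v_*$ and $v_{Q'}\le2v_Q$ for all $Q'\sim Q$ is $\lesssim m+P$.

*Proof.* Select at least a fraction $3^{-d}$ of these cubes, $Q_j$, with nonoverlapping triples. Take smooth cutoffs $\phi_j$ equal to $1$ on $Q_j$ and supported in $2Q_j$, with $|\nabla\phi_j|\le C/l$ and $|\Delta\phi_j|\le C$. Fix $l$ so large that $q(\phi_j)\le-v_{Q_j}/2$.

For $\phi=\sum b_j\phi_j$ put $M^2=\sum|b_j|^2v_{Q_j}$ and $F=-\chi L\phi$. Then $\|F\|_2\lesssim M$. The Hölder and Sobolev inequalities on each $2Q_j$ give $\|F\|_{H^{-1}}\lesssim v_*^{c}M$ for some $c>0$. Also $\psi=0$ on $2Q_j$, so $w_0=1$ on $\Omega\cap2Q_j$.

For $i=1,\dots,d$, take $t=x_i$ as time. Put $\kappa_i=(1-|\xi|^2+\xi_i^2)_+^{1/2}$ and
$$u_i(t)=-\int_{-\infty}^t\kappa_i\sin((t-t')\kappa_i)F(t')\,dt',$$
with $\kappa_i$ acting as a Fourier multiplier. Then $Lu_i=\kappa_i^2F$.

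The bounded Lipschitz function $\sum\kappa_i^2$ equals $1$ on the unit sphere. Hence $\hat u_0=(1-\sum\kappa_i^2)(|\xi|^2-1)^{-1}\hat F$ satisfies $\|u_0\|_{H^1}\lesssim\|F\|_{H^{-1}}$. The sum $u=\sum_{i=0}^du_i$ solves $Lu=F$, so $L(\phi+u)=0$ in $\Omega$.

Up to constants, the map $F\mapsto w_0^{1/2}(u_i,\nabla u_i)$ is a block of the operator $V$ for $\mathcal U=e^{i\xi_t(t-t')}$ and $\mathcal O=w_0^{1/2}([1],[\xi_1],\dots,[\xi_d])$. Apply Lemma 4(b) with $\varepsilon=N$. After $\lesssim NP$ linear conditions on $(b_j)$,
$$\|(u,\nabla u)\|_{w_0}\lesssim(v_*^c+N^{-1})M.$$
Since $\psi F=0$,
$$q(u)=\int(\chi-\psi)(|\nabla u|^2-|u|^2)-\operatorname{Re}\int\bar u\,\nabla\psi\cdot\nabla u.$$
Thus $|q(u)|\lesssim\|(u,\nabla u)\|_{w_0}^2$, and also $|q(\phi,u)|\lesssim M\|(u,\nabla u)\|_{w_0}$. For small $v_*$ and large $N$ we get $q(\phi+u)\le-M^2/4$ on this subspace. Its dimension is therefore at most $m$. ∎

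### The exterior weight

**Lemma 7.** Suppose $m\le P$. There is a compactly supported $0\le\beta\le1$, vanishing on $\Omega$, such that, with $w=\max(w_0,\beta)$,
$$\int w\lesssim P,\qquad\int_Qw\le3\int_Q\beta\ \text{ for every cube }Q,\qquad\langle\Phi(D)\beta,\chi\rangle\le-c_dP .$$

*Proof.* Let $v\le v_*$ be small and $\rho$ large. Call $Q$ *heavy* if $v_Q>v$, and *light* otherwise. By (3.3), $\lesssim P/v$ heavy cubes touch a light one.

Choose $0\le\varphi\le1$ equal to $1$ within distance $\rho$ of the heavy cubes and $0$ beyond distance $3\rho$, with $|\nabla^j\varphi|\lesssim\rho^{-j}$ for $j\le d$. Let $\chi_1=v_Q/l^d$ on $Q$, and set
$$\beta=(1-\chi)\big(\varphi+(1-\varphi)\chi_1\big)=\varphi-\chi+\gamma,\qquad\gamma=(1-\varphi)\big(\chi+(1-\chi)\chi_1\big).$$
By (3.3), $\int w\le C_{v,\rho}P$.

The second assertion has three cases. On a full cube, $w=\beta$. On a non-full cube touching a full one, $\int_Q\beta\ge l^d/2$. On any other cube, $w_0=\chi$ and $\int_Q\beta\ge v_Q/2$.

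To estimate $\gamma$, start at a light cube with $v_Q>0$. As long as the current cube is light and has a neighbour with more than twice its mass, move to that neighbour. The chain ends at a light cube counted in Lemma 6, or at a heavy cube touching a light one. If its endpoint $Q^*$ is $j$ lattice steps from $Q$, then $v_Q\le2^{-j}v_{Q^*}$. Therefore
$$\|\gamma\|_2^2\le\int\gamma\lesssim(v+v^{-1}e^{-c\rho})P .$$
By Lemma 5, $|\langle\Phi(D)\gamma,\chi\rangle|\lesssim\|\gamma\|_2\sqrt P$.

Next write $\Phi=|\eta|^2\hat k+\Phi_1$, where $k$ is Schwartz and $\Phi_1$ is bounded and supported in $|\eta|\ge1$. By (2.1), $\|\nabla k*\chi\|_1\lesssim P$. Hence
$$|\langle\Phi(D)\varphi,\chi\rangle|\lesssim\|\nabla\varphi\|_\infty P+\|\nabla^d\varphi\|_2\sqrt P\lesssim(\rho^{-1}+v^{-1/2}\rho^{-d/2})P .$$
Finally, $\langle\Phi(D)\chi,\chi\rangle\gtrsim P$ by (2.2) and Lemma 5. Choose $v$ small and then $\rho$ large, both depending only on $d$. ∎

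## 4. A family of solutions with negative trace

Assume $m\le P$. The functions $\psi,\beta,w$ do not depend on the time direction $e$. Fix $a=1/100$, and let $\delta,s\in(0,1)$ be small parameters. Dependence of constants on $\delta$ is shown by a subscript.

### 4.1 The first-order system

Write $Lu=f_0+\partial_tf_1$ as
$$\dot u=p-f_1,\qquad\dot p=-(1+\Delta_y)u-f_0.\tag{4.1}$$
For $U=(u,\nabla_yu,p)$ put $\mathcal E(U,\tilde U)=p\bar{\tilde p}+\nabla_yu\cdot\nabla_y\bar{\tilde u}-u\bar{\tilde u}$. If $U\in L^2_{\rm loc}$ solves (4.1) with $f\in L^2$, testing against $\psi\bar u$ gives
$$\int\chi\,\mathcal E(U,U)=B(U,U)+B_1(U,f),\tag{4.2}$$
where
$$B(U,\tilde U)=\int\Big[(\chi-\psi)\mathcal E(U,\tilde U)-\tfrac12\dot\psi\,(u\bar{\tilde p}+p\bar{\tilde u})+\tfrac12(\Delta_y\psi)u\bar{\tilde u}\Big],$$
$$B_1(U,f)=\operatorname{Re}\int\psi\,(f_0\bar u+f_1\bar p).$$
Note that $|B(U,\tilde U)|\lesssim\|U\|_w\|\tilde U\|_w$. If $f=0$ on $\Omega$, then $Lu=0$ in $\Omega$ and the left side of (4.2) is $q(u)$.

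### 4.2 Propagating waves and feedback

Let $\Pi$ be the Fourier projection onto $|\xi'|<1$. Put $\alpha_0=i\kappa^a/\xi_t$ and $\alpha_1=\kappa^a$; both lie in $\mathcal K$. Then
$$[\kappa^{-a}][\alpha_1]^*=[i\xi_t\kappa^{-a}][\alpha_0]^*=\Pi,\qquad[\kappa^{-a}][\alpha_0]^*=[i\xi_t\kappa^{-a}][\alpha_1]^*=0.\tag{4.3}$$
Consequently, if
$$\dot\Psi=i\xi_t\Psi-[\alpha_0]^*f_0-[\alpha_1]^*f_1,\tag{4.4}$$
then $u^{\rm pr}=[\kappa^{-a}]\Psi$ and $p^{\rm pr}=[i\xi_t\kappa^{-a}]\Psi$ solve (4.1) with source $\Pi f$.

Frequencies near $|\xi'|=1$ require a filter. On the time slice $t$, define
$$X=\beta^{1/2}\omega(D_y)\beta^{1/2},\qquad\omega(\xi')=\big|1-|\xi'|^2\big|^{a-1}1_{|\xi'|<2},\qquad\Gamma=(1+\delta X)^{-1/2}.$$
With $b(t)=\int\beta(y,t)\,dy$, we have $\operatorname{tr}X\lesssim b(t)$ and $\beta^{1/2}[\alpha_j][\alpha_j]^*\beta^{1/2}\le X$. Splitting $\omega$ at height $\varepsilon^{a-1}$ shows that, for $\varepsilon\le1$,
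$$0\le R\le1,\quad\operatorname{tr}R\lesssim\varepsilon\,b(t)\quad\Longrightarrow\quad\operatorname{tr}(RX)\lesssim\varepsilon^ab(t).\tag{4.5}$$
Since $(1-\Gamma)^2\le\delta X$, it follows that
$$\|(1-\Gamma)\beta^{1/2}[\alpha_j]\|_{HS}^2\lesssim\delta^ab(t).\tag{4.6}$$

For $\tau\in[0,s^2]$, close the loop in (4.4) by
$$z=\mathcal C(t)\Psi:=\big(\Gamma\beta^{1/2}[\alpha_0]\Psi,\ \beta^{1/2}[\alpha_1]\Psi\big),$$
$$h=(sJ+i\tau)z,\qquad f=\big(\beta^{1/2}\Gamma h_0,\ \beta^{1/2}h_1\big),$$
where $J(z_0,z_1)=(-z_1,z_0)$. The source $f$ vanishes on $\Omega$. Equation (4.4) becomes
$$\dot\Psi=i\xi_t\Psi-\mathcal C^*(sJ+i\tau)\mathcal C\Psi .$$
The generator is skew-adjoint, so the propagator $\mathcal U^\tau$ is unitary. Also $\|\mathcal C\|^2\le2/\delta$ and $\|\mathcal C\|_{HS}^2\lesssim b(t)$.

Let $\mathcal X=L^2([0,s^2],s^{-2}d\tau;\mathcal K)$. Given $g\in\mathcal X$, solve for each $\tau$ with data $g(\tau)$ at a time preceding $\operatorname{supp}w$, and average over $\tau$. From now on $\Psi,z,h,f$ denote these averages. They are linear in $g$ and satisfy (4.4).

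For a quadratic expression in $g$, let $\mathbb E$ denote its sum over an orthonormal basis of $\mathcal X$. The map $\Psi(t):\mathcal X\to\mathcal K$ satisfies $\Psi(t)\Psi(t')^*=s^{-2}\int_0^{s^2}\mathcal U^\tau(t,t')\,d\tau$. Hence
$$\Psi(t)\Psi(t)^*=1,\qquad\big\|\Psi(t)\Psi(t')^*-e^{i\xi_t(t-t')}\big\|\le C_\delta s|t-t'|.\tag{4.7}$$
Using also Lemma 4(c) with $\mathcal O=\mathcal C$, we obtain
$$\|z\|_{L^2}\lesssim s^{-1}\|g\|,\qquad\|h\|_{L^2}\lesssim\|g\|,\qquad\|h(t)\|\le C_\delta s\|g\|,\qquad\mathbb E\|h\|_{L^2}^2\lesssim s^2P.\tag{4.8}$$

Write $h=sJz+h'$. Since $\tau\le s^2$, the norm bounds for $h$ hold for $h'$ with an extra factor $s$. Correspondingly $f=sF+f'$, where
$$F=\big(-\beta^{1/2}\Gamma\beta^{1/2}[\alpha_1]\Psi,\ \ \beta^{1/2}\Gamma\beta^{1/2}[\alpha_0]\Psi\big).$$

### 4.3 Evanescent waves

At frequencies $\zeta$ with $|\zeta'|>1$, put $\vartheta=(|\zeta'|^2-1)^{1/2}$ and solve (4.1) by
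$$\hat u^{\rm ev}=\frac{\hat f_0+i\zeta_t\hat f_1}{\zeta_t^2+\vartheta^2},\qquad\hat p^{\rm ev}=\frac{i\zeta_t\hat f_0+\vartheta^2\hat f_1}{\zeta_t^2+\vartheta^2}.\tag{4.9}$$
For dyadic $\theta<1$, let $\Pi_\theta$ project onto the shell $\theta\le\vartheta<2\theta$, whose measure in $\zeta'$ is $\lesssim\theta^2$. Let $\Pi_1$ project onto $\vartheta\ge1$. Let $E_\theta f$ be the vector $U$ given by (4.9) with source $\Pi_\theta f$. Each $E_\theta$ is bounded on $L^2(\mathbb R^d)$.

For $\theta<1$, $E_\theta f$ is a time convolution of $\Pi_\theta(f_0/\theta,f_1)$ with multipliers of size $\lesssim e^{-\theta|t|}$. Point evaluation on the shell has norm $\lesssim\theta$. The filter gives
$$\|\Pi_\theta\beta^{1/2}\Gamma\|^2\lesssim\theta^{2-2a}\|\Gamma X\Gamma\|\le\theta^{2-2a}/\delta .$$
Therefore
$$|E_\theta f(y,t)|\le C_\delta\theta^{1-a}\int e^{-\theta|t-t'|}\|h(t')\|\,dt'.$$
For a linear functional of $g$, $\mathbb E|\cdot|^2$ is its squared norm. So (4.8) gives
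$$\big(\mathbb E|E_\theta f(x)|^2\big)^{1/2}\le C_\delta\,\theta^{-a}\min(s,\theta^{1/2})\qquad(\theta<1),\tag{4.10}$$
with an extra factor $s$ for $f'$.

Thus $U^{\rm ev}=\sum_\theta E_\theta f$ converges in $L^2_{\rm loc}$, and $\mathbb E\|U^{\rm ev}\|_w^2\le C_\delta s^{2-4a}P$. The function $u=u^{\rm pr}+u^{\rm ev}$ solves $Lu=0$ in $\Omega$, and $g\mapsto u$ is Hilbert–Schmidt into $H^1(\Omega)$.

### 4.4 The trace

**Proposition 8.** There are $\delta,s$ depending only on $d$, and a direction $e$, such that $\mathbb E\,q(u)\le-c_dP$.

*Proof.* **Step 1: reduction to a cross term.** By the first identity in (4.7), $\mathbb E\,\mathcal E(U^{\rm pr},U^{\rm pr})$ and $\mathbb E\,u^{\rm pr}\overline{p^{\rm pr}}$ vanish identically, and $\mathbb E|u^{\rm pr}|^2$ is constant. Hence $\mathbb EB(U^{\rm pr},U^{\rm pr})=0$. Also $\mathbb E\|U^{\rm pr}\|_w^2\lesssim P$.

If $\Gamma$ is replaced by $1$ in $F$, the two terms of $\mathbb EB_1(U^{\rm pr},F)$ cancel by (4.3). Thus (4.2), (4.6), (4.8) and (4.10) give
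$$\mathbb E\,q(u)=2s\operatorname{Re}\sum_{\theta\ge s^4}S_\theta+O(\delta^{a/2}sP)+O_\delta(s^{3/2}P),\qquad S_\theta=\mathbb EB(E_\theta F,U^{\rm pr}).\tag{4.11}$$

**Step 2: the free value.** Define $S_\theta^0$ like $S_\theta$, but with $\Gamma=1$ and $\Psi(t)=e^{i\xi_tt}\Psi(0)$. Apply (4.2) to $U^{\rm pr}+E_\theta F$ and take the terms linear in $F$. Again $\mathbb EB_1(U^{\rm pr},\Pi_\theta F)=0$ by (4.3). So
$$\operatorname{Re}S^0_\theta=\operatorname{Re}\int\chi\,\mathbb E\,\mathcal E(E_\theta F,U^{\rm pr}).$$
In the free case $\mathbb E$ is integration over plane waves against $(2\pi)^{-n}d\nu$.

Take the plane wave $\xi$ and the Fourier component $e^{i\eta\cdot x}$ of $\beta$, and put $\zeta=\xi+\eta$. By (4.9), their contribution to $\mathcal E$ is $e^{i\eta\cdot x}$ times
$$1-\frac{(\xi\cdot\zeta-1)(\xi_t+\zeta_t)}{\xi_t(|\zeta|^2-1)}=-\frac{\eta_t}{2\xi_t}+\frac{|\eta|^2(2\xi_t+\eta_t)}{2\xi_t(|\zeta|^2-1)}.$$
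By (3.1), the mean over $\xi_t=\pm\kappa$ is $|\eta|^2(\kappa^2+\varrho)/(A_+A_-)$. This is the nonnegative integrand of (3.2). Since $\Phi$ is bounded, we may sum over shells and average over $e$. Lemma 7 gives
$$\int\operatorname{Re}\sum_\theta S_\theta^0\,de=(2\pi)^{-n}\langle\Phi(D)\beta,\chi\rangle\le-c_dP.\tag{4.12}$$

**Step 3: a fixed shell.** We claim
$$|S_\theta-S_\theta^0|\le C_\theta(\delta^{a/2}+C_\delta s)P.\tag{4.13}$$
Replacing $\Gamma$ by $1$ in $F$ costs $C_\theta\delta^{a/2}P$, by (4.6). What remains has the form
$$\iint\operatorname{tr}\big(A(t)^*E_\theta(t-t')\tilde A(t')\Psi(t')\Psi(t)^*\big)\,dt\,dt',$$
with $\int(\|A\|_{HS}^2+\|\tilde A\|_{HS}^2)\,dt\lesssim P$. The time kernel satisfies $\int|t|\,\|E_\theta(t)\|\,dt\le C_\theta$, so (4.7) and Young's inequality prove (4.13). For $\theta=1$, first restrict to $\vartheta\le N$ and use the uniform bound $\|E_1(t)\|\lesssim|t|^{-1}e^{-|t|/2}$.

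**Step 4: shells close to $|\zeta'|=1$.** We claim that, for $\theta<1$,
$$\int|S_\theta|\,de\lesssim\theta^{-2a}\big(\theta^{1/2}+C_\delta s^{1/4}\big)P,\qquad\int|S_\theta^0|\,de\lesssim\theta^{1/2-2a}P.\tag{4.14}$$
It matters that the implied constants do not depend on $\delta$.

Put $\chi_0=\chi-\psi$. Then $B(U,U^{\rm pr})=\int(u\bar Y_0+p\bar Y_1)$, where
$$Y_0=-\operatorname{div}_y(\chi_0\nabla_yu^{\rm pr})-\chi_0u^{\rm pr}-\tfrac12\dot\psi\,p^{\rm pr}+\tfrac12(\Delta_y\psi)u^{\rm pr},$$
$$Y_1=\chi_0p^{\rm pr}-\tfrac12\dot\psi\,u^{\rm pr}.$$
The integral of $\kappa^{-2a}$ over any subset of the unit ball of measure $\lesssim\theta^2$ is $\lesssim\theta^{2-2a}$. So $\Psi(t)\Psi(t)^*=1$ and Plancherel in $y$ give
$$\mathbb E\|\Pi_\theta Y_j\|^2\lesssim\theta^{2-2a}P.\tag{4.15}$$
Similarly $\mathbb E\|F_1\|^2\lesssim P$, and
$$\mathbb E\|\Pi_\theta F_0\|^2\le\int\|\Pi_\theta\beta^{1/2}\|_{HS}^2\,dt\lesssim\theta^2P.$$
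By (4.9), the components of $E_\theta F$ therefore satisfy $\mathbb E\|p\|^2+\mathbb E\|(\zeta_t^2+\theta^2)^{1/2}\hat u\|^2\lesssim P$. For any $r\in[\theta,1]$, Cauchy–Schwarz now gives
$$|S_\theta|\lesssim\theta^{1-a}P+\theta^{-1}\sqrt{PH},\qquad H=\mathbb E\int\frac{r^2}{\zeta_t^2+r^2}\big|\widehat{\Pi_\theta Y_0}\big|^2d\zeta.\tag{4.16}$$
The multiplier in $H$ has time kernel $\frac r2e^{-r|t|}$. By (4.7) and (4.15), $H$ differs from its free value $H^0$ by at most $C_\delta(s/r)\theta^{2-2a}P$.

For the plane wave $\xi$, at frequency $\zeta=\xi+\eta$,
$$\hat Y_0=\kappa^{-a}\Big[(\xi'\cdot\zeta'-1)\hat\chi_0(\eta)+\tfrac12(\xi_t\eta_t-|\eta'|^2)\hat\psi(\eta)\Big].$$
On the shell, $|\eta'|\le3$, $\kappa^2\le3|\eta'|$ and $|\xi'\cdot\zeta'-1|\le4|\eta'|$. Hence
$$|\hat Y_0|^2\lesssim\kappa^{-2a}\min(|\eta|,1)\big(|\hat\chi_0(\eta)|^2+|\widehat{\nabla\psi}(\eta)|^2\big).\tag{4.17}$$
The last bracket is independent of $e$ and has integral $\lesssim P$.

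We need the following geometric estimate, for every $\eta$ and $v\ge\theta$:
$$\min(|\eta|,1)\iint1\{0\le|\zeta'|^2-1\le4\theta^2,\ |\zeta_t|\le v\}\,d\nu(\xi)\,de\lesssim\theta^2v.\tag{4.18}$$
For $v\ge1/4$ it follows from the measure of the shell. Let $v<1/4$, and put $z=\xi\cdot\eta/|\eta|$ and $R=|\zeta|^2-1=|\eta|^2+2|\eta|z$. The conditions force $0\le R\le5v^2$, $|\eta|\le3$, and $R-4\theta^2\le(\zeta\cdot e)^2\le R$. For fixed $\xi$, the admissible $e$ therefore have measure $\lesssim\theta^2R^{-1/2}$. Moreover,
$$\int_{0\le R\le5v^2}R^{-1/2}dz\lesssim v/|\eta|.$$
For $d\ge3$ the density of $z$ is bounded, and (4.18) follows. For $d=2$ the density is $c(1-z^2)^{-1/2}$, and we use
$$\kappa\le|\zeta_t|+|\xi\wedge\zeta|\le R^{1/2}+3(1-z^2)^{1/2}.$$
The second term cancels the singular density. The first contributes $\lesssim\theta^2\sigma\{0\le R\le5v^2\}\lesssim\theta^2v|\eta|^{-1/2}$. This proves (4.18).

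Now use (4.17). Where $\kappa\ge\theta^2$, bound $\kappa^{-2a}$ by $\theta^{-4a}$ and sum (4.18) over $v=2^jr$ with weights $4^{-j}$. The remaining region has $\int\kappa^{-2a}d\nu\lesssim\theta^{4-4a}$. We obtain
$$\int H^0\,de\lesssim\theta^{2-4a}rP.$$
Taking $r=\max(\theta,\sqrt s)$ in (4.16), or $r=\theta$ in the free case, proves (4.14).

**Step 5: choice of parameters.** Use (4.13) for $\theta\ge\theta_1$ and (4.14) for $\theta<\theta_1$. With (4.11) and (4.12),
$$\frac1{sP}\int\mathbb E\,q(u)\,de\le-c_d+C\theta_1^{1/2-2a}+C_{\theta_1}\delta^{a/2}+C_{\theta_1,\delta}\,s^{1/4-8a}.$$
Choose $\theta_1$, then $\delta$, then $s$ small. ∎

## 5. Proof of Theorem 1

Suppose the theorem fails. Then there is a sequence of domains with $m/P\to0$. Apply Proposition 8 to each, and rotate so that $e$ is fixed. The parameters $s,\delta$ are now dimensional constants.

The form $g\mapsto q(u)$ defines a trace class operator on $\mathcal X$. Its negative spectral subspace has dimension at most $m$. Let $\mathbb E_-$ denote summation over an orthonormal basis of that subspace. Then
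$$\mathbb E_-q(u)\le\mathbb E\,q(u)\le-c_dP.\tag{5.1}$$

By (4.2), $|q(u)|\lesssim\|U^{\rm pr}\|_w^2+\|U^{\rm ev}\|_w^2+\|h\|^2$. By (4.8),
$$\mathbb E_-\big(\|z\|^2+\|h\|^2\big)\lesssim m=o(P).\tag{5.2}$$
Use (5.2) on finitely many shells and (4.10) on the rest. This gives $\mathbb E_-\|U^{\rm ev}\|_w^2=o(P)$. To contradict (5.1), it remains to prove the same for $U^{\rm pr}$.

By (4.7), $\mathbb E_-|[\alpha]\Psi(x)|^2\lesssim\|\alpha\|_{\mathcal K}^2$ at every point $x$. So along a subsequence the limits
$$\langle T_w\alpha,\tilde\alpha\rangle=\lim\frac1P\,\mathbb E_-\int w\,[\alpha]\Psi\,\overline{[\tilde\alpha]\Psi}\,dx$$
define a bounded operator $T_w\ge0$ on $\mathcal K$. Define $T_\beta$ likewise. The components of $U^{\rm pr}$ have the form $[\alpha]\Psi$, so it suffices to show $T_w=0$.

Call $\xi'/\xi_t$ the *velocity* of $\xi$.

**Lemma 9.** Let $\alpha,\tilde\alpha$ be smooth and supported off the equator. If the velocities on their supports lie in disjoint compact convex sets, then $\langle T_\beta\alpha,\tilde\alpha\rangle=0$.

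*Proof.* Take disjoint open convex neighbourhoods $G,\tilde G$ of these sets. Choose a smooth $0\le\phi\le1$ equal to $1$ on $\operatorname{supp}\alpha$, with velocities in a compact subset of $G$. Put
$$\mathcal O(t)=\beta^{1/2}\big([\alpha],[\phi\alpha_0],[\phi\alpha_1]\big),$$
and define $\tilde\phi,\tilde{\mathcal O}$ likewise. By (4.4),
$$\partial_t(\phi\Psi)=i\xi_t\phi\Psi+\mathcal O^*k,\qquad k=-(0,\Gamma h_0,h_1),$$
and similarly with tildes. Let $\pi$ project onto the first component, and put $N=\tilde{\mathcal O}^*\pi\mathcal O$. We must show that
$$I=\mathbb E_-\int\langle N\phi\Psi,\tilde\phi\Psi\rangle\,dt=o(P).$$

For small $\varepsilon>0$, solve with zero initial data
$$\dot Z=i(\xi_tZ-Z\xi_t)+N-\varepsilon\big(\tilde{\mathcal O}^*\tilde{\mathcal O}Z+Z\mathcal O^*\mathcal O\big).$$
Let $t_1$ be a time after $\operatorname{supp}\beta$. Let $V,\tilde V$ be the operators of Lemma 4 for $\mathcal O,\tilde{\mathcal O}$ and the free propagator. The energy identity and Duhamel's formula give
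$$\tfrac12\|Z(t_1)\|_{HS}^2+\varepsilon\int\big(\|\tilde{\mathcal O}Z\|_{HS}^2+\|Z\mathcal O^*\|_{HS}^2\big)dt=\operatorname{Re}\int\operatorname{tr}(N^*Z)\,dt=\operatorname{Re}\langle\pi\tilde V_\varepsilon\pi,V_\varepsilon\rangle_{HS}.\tag{5.3}$$

The kernel of $V$ is $\beta^{1/2}(x)1_{t>t'}K(x-x')\beta^{1/2}(x')$ with $K$ bounded. By nonstationary phase, $K$ decays rapidly in $\{t>0\}$ outside the convex cone $\{t>0,\ y/t\in G\}$.

Write $V=V^c+R$, where $V^c$ is the part with $x-x'$ in this cone. Then $\|R\|\le C$ and $\|R\|_{HS}\le C\sqrt P$, with $C$ depending only on $d$ and the symbols. For small $\varepsilon$, Lemma 4(a) gives $\|(1+\varepsilon V^c)^{-1}\|\le2$. Hence
$$V_\varepsilon-V^c(1+\varepsilon V^c)^{-1}=(1+\varepsilon V)^{-1}R(1+\varepsilon V^c)^{-1}$$
has Hilbert–Schmidt norm at most $C\sqrt P$.

By the Neumann series, the kernel of $V^c(1+\varepsilon V^c)^{-1}$ is still supported in the cone. The cone for $\tilde V$ is disjoint from it, so these two main terms are orthogonal in (5.3). Since $V_\varepsilon$ and $\tilde V_\varepsilon$ have Hilbert–Schmidt norm at most $C\sqrt{P/\varepsilon}$, the quantity (5.3) is at most $C\varepsilon^{-1/2}P$.

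Finally,
$$\partial_t\langle Z\phi\Psi,\tilde\phi\Psi\rangle=\langle N\phi\Psi,\tilde\phi\Psi\rangle+\langle Z\mathcal O^*(k-\varepsilon\mathcal O\phi\Psi),\tilde\phi\Psi\rangle+\langle\tilde{\mathcal O}Z\phi\Psi,\,k-\varepsilon\tilde{\mathcal O}\tilde\phi\Psi\rangle .$$
Integrate and apply $\mathbb E_-$. Each $\Psi(t)$ is a contraction, so the boundary term is at most $\sqrt m\,\|Z(t_1)\|_{HS}$. Cauchy–Schwarz, (5.2) and (5.3) give
$$|I|\le C\varepsilon^{-3/4}\sqrt P\,\big(\sqrt m+\varepsilon\sqrt P\big).$$
Thus $\limsup|I|/P\le C\varepsilon^{1/4}$ for every small $\varepsilon$. ∎

**The operator $T_\beta$ vanishes.** By Lemma 9, partitions of unity and approximation, $T_\beta$ has no matrix elements between disjoint measurable sets of velocities. Velocity determines $\xi$ exactly up to sign. So $T_\beta$ commutes with multiplication by every bounded even function of $\xi$.

By (5.2), $T_\beta\alpha_1=0$. For any $N\ge1$,
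$$\|\beta^{1/2}[\alpha_0]\Psi(t)\|^2\le(1+\delta N)\|z_0(t)\|^2+\|1_{X>N}\,\beta^{1/2}[\alpha_0]\Psi(t)\|^2.$$
By (4.5), $\mathbb E_-$ of the last term is at most $\operatorname{tr}(1_{X>N}X)\lesssim N^{-a}b(t)$. Integrating in $t$, using (5.2), and letting $N\to\infty$ gives $T_\beta\alpha_0=0$.

Now $\alpha_1$ is even, $\alpha_0$ is odd, and both are nonzero almost everywhere. Their multiples by bounded even functions span a dense subspace of $\mathcal K$. Hence $T_\beta=0$.

**The operator $T_w$ vanishes.** Let $\alpha$ be bounded and put $\alpha^{x_0}=e^{i\xi\cdot x_0}\alpha$. Since $\dot\Psi=i\xi_t\Psi-\mathcal C^*h$, Duhamel's formula gives
$$\big\|([\alpha]\Psi)(\cdot+x_0)-[\alpha^{x_0}]\Psi\big\|_{L^2(\mathbb R^d)}\lesssim\|\alpha\|_\infty|x_0|\,\|h\|.$$
The cube inequality of Lemma 7 implies $w*1_{B_1}\le3\,\beta*1_{B_R}$ for some $R=R(d)$. Integrate this against $P^{-1}\mathbb E_-|[\alpha]\Psi|^2$. By (5.2) and dominated convergence,
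$$\int_{B_1}\langle T_w\alpha^{x_0},\alpha^{x_0}\rangle\,dx_0\le3\int_{B_R}\langle T_\beta\alpha^{x_0},\alpha^{x_0}\rangle\,dx_0=0 .$$
The left integrand is continuous and nonnegative, so $T_w\alpha=0$. Thus $T_w=0$, which contradicts (5.1). Theorem 1 is proved. ∎

## 6. Proof of Theorem 3

Put
$$A=\tfrac d4W^{2/d},\qquad p=\tfrac15W^{-2/d},\qquad\varepsilon=\frac p{40A^2}.$$
Then $A\ge15$ and $\varepsilon A\le1/3000$. Scale so that $\lambda=1+\varepsilon$. Then $W_0:=(2\pi)^{-d}\omega_d|\Omega|$ lies in $[0.999W,W]$.

**Resolvent bounds.** Let $G=(-\Delta-1-i0)^{-1}=i\int_0^\infty e^{it(\Delta+1)}dt$. For every $h\in\mathbb R^d$, unitarity and the dispersive estimate give
$$\|1_{\Omega+h}G\chi\|\le\int_0^\infty\min\big(1,|\Omega|(4\pi t)^{-d/2}\big)dt=\frac d{d-2}\big(W_0\,\Gamma(\tfrac d2+1)\big)^{2/d}\le A.$$
Here $\Gamma$ is Euler's function, and we used the Stirling bound
$$\Gamma(\tfrac d2+1)^2\le\tfrac12e^2d\,(d/2e)^d.\tag{6.1}$$

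Let $R=(1-\Delta)^{-1}=\int_0^\infty e^{-t}e^{t\Delta}dt$, so that $G=R+2RG$. Bessel's inequality for the Gaussian measure gives $|\nabla e^{t\Delta}f|^2\le(2t)^{-1}e^{t\Delta}|f|^2$. Hence
$$\|\chi\nabla G\chi\|\le\tfrac12+\sqrt{2\pi}\,A\le3A .$$

**The trace.** For $|\xi|=1$ put $e_\xi=e^{i\xi\cdot x}$, and solve $u_\xi=e_\xi+\varepsilon G\chi u_\xi$ in $L^2(\Omega)$ by a Neumann series. Then $-\Delta u_\xi=\lambda u_\xi$ in $\Omega$. Since $q_1(e_\xi)=0$, expansion and the two resolvent bounds give
$$q_\lambda(u_\xi)\le\varepsilon\big(2\operatorname{Re}q_1(G\chi e_\xi,e_\xi)-|\Omega|\big)+20\varepsilon^2A^2|\Omega|.$$
By Plancherel, the bracket equals
$$-\operatorname{p.v.}\int|\hat\chi(\eta)|^2\frac{|\eta|^2}{|\eta|^2+2\xi\cdot\eta}\,d\eta .$$

Average over $\xi$. The variable $z=\xi\cdot\eta/|\eta|$ has a symmetric unimodal density, so its law is a mixture of uniform laws on intervals $[-b,b]$ with $b\le1$. For each such law, with $r=|\eta|$, the principal-value mean of $r/(r+2z)$ is
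$$\frac r{4b}\log\Big|\frac{r+2b}{r-2b}\Big|\ge\min(1,r^2/4).$$
The probability density $|\hat\chi|^2/|\Omega|$ is bounded by $W/\omega_d$. Comparison with the uniform density on the ball of radius $W^{-1/d}$ gives
$$\int\min(1,|\eta|^2/4)\,|\hat\chi|^2\ge\frac d{4(d+2)}W^{-2/d}|\Omega|\ge p|\Omega| .$$
Thus, with $d\xi$ the normalized measure on the sphere,
$$\int q_\lambda(u_\xi)\,d\xi\le-\frac{p^2|\Omega|}{80A^2}.\tag{6.2}$$

**Counting.** The left side of (6.2) is the trace of the form $g\mapsto q_\lambda(\int g(\xi)u_\xi\,d\xi)$ on $L^2(d\xi)$. Let $T$ have kernel $\int e^{i\xi\cdot(x-x')}d\xi$. Then $\operatorname{Im}G=\frac{\pi dW_0}{2|\Omega|}T$. Since $q_\lambda(u)\ge-\lambda\|u\|^2$, every eigenvalue of the form is at least
$$-\frac{1+\varepsilon}{(1-\varepsilon A)^2}\|\chi T\chi\|\ge-\frac{2A|\Omega|}{3dW}.$$
At most $m(\lambda)$ eigenvalues are negative. Hence
$$m(\lambda)\ge\frac{3dWp^2}{160A^3}\ge\frac{W^{1-10/d}}{25d^2}.$$

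**Consequences.** Take $\lambda=\lambda_k$. Let $j$ be the first positive zero of the Bessel function of order $d/2-1$. The Faber–Krahn inequality gives $W\ge(j/2)^d\,\Gamma(d/2+1)^{-2}$.

By [QW], $j\ge d/2-1+1.855\,(d/2-1)^{1/3}$. For $d\ge60$ this gives $2j/d\ge1+2.39\,d^{-2/3}$, and so $(2j/d)^d\ge\exp(2d^{1/3})$. With (6.1),
$$W\ge\frac{2\exp(2d^{1/3})}{e^2d}\Big(\frac e2\Big)^d\ge10\Big(\frac e2\Big)^d.\tag{6.3}$$
Therefore $m(\lambda_k)\ge(e/2)^{d-10}/(4d^2)$. This exceeds $300$ at $d=60$, and its ratio to $d$ increases with $d$. By (1.1), $\mu_{k+d}\le\lambda_k$.

The first inequality in (6.3) also gives $m(\lambda_k)\ge C(e/2)^d$ for $d\ge60$, with $C$ absolute. For $d<60$ the shift is at least $1$ by Corollary 2, so it suffices to decrease $C$. ∎
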